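# Short SLE curves: the central charge and a cycloid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\gamma$ be an $SLE_\kappa$ curve in the upper half plane from $0$ to $1$, with $\kappa\le 8/3$. We find two-term asymptotics for the logarithm of the probability that the natural length of $\gamma$ is small, and for the logarithm of its Laplace transform. The second term is given explicitly by the first term and the central charge. For $\kappa<8/3$ we prove that the curve conditioned to be short converges, after a vertical magnification, to an arch of a cycloid.

## 1 Introduction

The Schramm–Loewner evolution $SLE_\kappa$ was introduced in [Sch] to describe scaling limits of curves in critical planar lattice models. For $\kappa<8$ its dimension is $d=1+\kappa/8$ [Be]. The continuum counterpart of the number of lattice steps is the *natural length* $L$. It was first constructed in [LS], and was identified with the $d$-dimensional Minkowski content in [LR]. For loop-erased random walk, which corresponds to $\kappa=2$, the rescaled number of steps converges to it [LV].

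Rezaei and Zhan [RZ] proved that the natural length in a bounded set has all moments, and proposed studying it through its moment generating function. Zhan [Z2] has since proved their conjecture that this function is finite, with the optimal exponent for the upper tail. For the lower tail, Holden and Yuan [HY] showed, in the whole-plane setting, that covering a unit distance with length at most $\varepsilon$ has probability between $\exp(-C\varepsilon^{-8/\kappa})$ and $\exp(-c\varepsilon^{-8/\kappa})$. Lattice bounds for $\kappa=2$ are in [BM]. These results do not describe the curve on the rare event.

In this paper we determine the lower tail to second order and find the shape of the curve. Throughout, we fix $\kappa\in(0,8/3]$ and set
$$d=1+\frac\kappa8,\qquad h=\frac{6-\kappa}{2\kappa},\qquad \mathbf c=\frac{(3\kappa-8)(6-\kappa)}{2\kappa}\le0,\qquad \Theta=\frac{\pi^2|\mathbf c|}{12}.$$
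The number $\mathbf c$ is the central charge. Constants $C,c\in(0,\infty)$ depend only on $\kappa$ and may change from line to line. Let $\gamma$ be an $SLE_\kappa$ curve in $\mathbb H$ from $0$ to $1$.

**Theorem 1.1.** *There is $m=m_\kappa\in(0,\infty)$ such that, as $M\to\infty$,*
$$\log \mathbb E\big[e^{-\lambda L(\gamma)}\big]=-M-\tfrac32\,\Theta^{2/3}M^{1/3}+o(M^{1/3}),\qquad M=m\lambda^{1/d},\tag{1.1}$$
$$\log \mathbb P[L(\gamma)\le\varepsilon]=-\frac{\kappa}{8+\kappa}M-\tfrac32\,\Theta^{2/3}M^{1/3}+o(M^{1/3}),\qquad M=m\Big(\frac m{d\varepsilon}\Big)^{8/\kappa}.\tag{1.2}$$

**Theorem 1.2.** *Let $\kappa<8/3$. Weight the law of $\gamma$ by $e^{-\lambda L(\gamma)}$, or condition it on $L(\gamma)\le\varepsilon$, and define $M$ accordingly. As $M\to\infty$, the set*
$$\big\{\big(\operatorname{Re}z,\ (M/\Theta)^{1/3}\operatorname{Im}z\big):z\in\gamma\big\}$$
*converges in probability, in the Hausdorff metric, to the cycloid*
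$$\Big\{\Big(\frac{t-\sin t}{2\pi},\frac{1-\cos t}{2\pi}\Big):0\le t\le2\pi\Big\}.$$

**Remarks.**

1. The constant $m$ is a line tension, defined with no wall alongside the curve. In that setting the correction to $-M$ is only $O(\log^3M)$; see Theorem 3.4. So the term of order $M^{1/3}$ is an effect of the boundary. For $\kappa=2$ its coefficient is $\frac32(\pi^2/6)^{2/3}$.

2. The proof shows that a short $SLE$ curve acts as a string under tension. At height $y$ it is repelled from $\mathbb R$ with energy $\pi|\mathbf c|/(24y)$ per unit length. This is the Casimir energy of conformal field theory [BCN, Af]. The equilibrium equation is that of a radial Kepler orbit, whose graph is a cycloid. We know of no earlier prediction of this shape for $SLE$.

3. Cutting and gluing bridges is classical for the self-avoiding walk [HW, Io], and we borrow that idea. An $SLE$ curve does not split into independent bridges. We move pieces between domains using reversibility and conformal restriction instead.

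4. We do not compute $m$, and we do not treat $\kappa>8/3$, since the proof uses the sign of $\mathbf c$. When $\mathbf c>0$ the force is attractive, and we conjecture that the curve sticks to the boundary.

Section 2 collects facts and estimates about $SLE$ and Brownian loops. Section 3 contains the cutting and gluing lemmas and constructs $m$. The main theorems are proved in Section 4.

## 2 Preliminaries

### 2.1 $SLE$ and natural length

A configuration $(D;a,b)$ is a simply connected domain with locally connected boundary, together with two prime ends. We write $\mathbb P_D$ for the law of $SLE_\kappa$ in $D$ from $a$ to $b$. The curve is simple and lies in $D$ apart from its end points [RS]. It has the domain Markov property (DMP), and its time reversal is an $SLE_\kappa$ curve from $b$ to $a$ [Z1].

By [LR], Minkowski content defines an atomless measure $L$ on the curve. It transforms with the factor $|F'|^d$ under a conformal map $F$, and the length of an arc depends only on its trace. In $(\mathbb H;0,\infty)$ the expectation of this measure has density
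$$C(\operatorname{Im}z)^{d-2}\sin^\alpha(\arg z),\qquad \alpha=8/\kappa-1\ge2-d.\tag{2.1}$$

We write $L[s,t]=L(\gamma[s,t])$, and $(\mathcal F_t)$ for the filtration of the curve. Let $\tau_x$ and $\sigma_r$ be the hitting times of $\{\operatorname{Re}z=x\}$ and $\{|z|=r\}$. Our reference configuration is $(\mathbb S;0,\infty)$, where $\mathbb S=\mathbb C\setminus(-\infty,0]$. Its law is denoted by $\widehat{\mathbb P}$.

### 2.2 Brownian loops

The Brownian loop measure $\mu$ of [LW] is the law of a Brownian bridge of duration $t$ rooted at $z$, integrated against $dA(z)\,dt/(2\pi t^2)$. Let $\mu_D(V,V')$ be the mass of the loops in $D$ that meet both $V$ and $V'$.

**Lemma 2.1.**

1. *If $V$ is covered by $N$ discs of radius $s$, the loops with diameter in $[s,2s]$ that meet $V$ have mass at most $CN$.*
2. *If $D$ is simply connected and $\partial D$ meets $B(0,s)$, the loops in $D$ of diameter at least $s$ that meet $B(0,s)$ have mass at most $C$.*
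3. *If $\ell\ge y>0$, the loops in a vertical strip of width $\ell$ that meet $\mathbb R$ and $\mathbb R+iy$ have mass at least $\frac{\pi\ell}{12y}(1-C\sqrt{y/\ell})$.*
4. *Let $V$ lie above height $y\ge1$ in a vertical strip of width $\ell$. For $s\ge2$, the loops of diameter at most $s$ that meet $V$ and $\mathbb R$ have mass at most $\frac{\pi\ell}{12y}+C\log s$.*

*Proof.* Part 1 follows from scale invariance. In part 2, Beurling's estimate bounds the mass of the loops with diameter comparable to $2^ks$ by $C2^{-k/2}$.

For parts 3 and 4, locate each loop by the abscissa of its leftmost point. The range $\varrho$ of a standard one-dimensional Brownian bridge satisfies $\mathbb E\varrho^2=\pi^2/6$. So the loops meeting $\mathbb R$ and $\mathbb R+iy$ have mass
$$\int_0^\infty \mathbb E(\sqrt t\,\varrho-y)^+\frac{dt}{2\pi t^2}=\frac{\mathbb E\varrho^2}{2\pi y}=\frac\pi{12y}$$
per unit length. By scaling, the loops of diameter at least $u$ that meet $\mathbb R$ have mass $C/u$ per unit length.

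Part 3 follows by discarding loops of diameter more than $\sqrt{\ell y}$. In part 4, a loop located at distance $u$ to the left of the strip has diameter at least $u\vee1$. Such loops contribute at most $C\int_0^sdu/(u\vee1)$. ∎

### 2.3 Changing the domain

Put $\zeta=|\mathbf c|/2$, and let $G_D$ be the Dirichlet Green's function. Ratios of Green's functions at prime ends are understood as limits. We use the boundary perturbation rule of [LSW] in two forms; see [La, Du].

If $D_1\subset D$ is simply connected and agrees with $D$ near $a$ and $b$, then
$$\frac{d\mathbb P_{D_1}}{d\mathbb P_D}(\gamma)=\Big(\frac{G_D(a,b)}{G_{D_1}(a,b)}\Big)^h\mathbf 1_{\{\gamma\subset D_1\}}\,e^{-\zeta\mu_D(\gamma,D\setminus D_1)}.\tag{2.2}$$

Next, let $(D;a,b)$ and $(D';a,b')$ agree near $a$. Let $\eta$ be the curve up to a stopping time, and $p$ its tip. On the event $\eta\setminus\{a\}\subset D\cap D'$,
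$$\frac{d\mathbb P_D}{d\mathbb P_{D'}}(\eta)=\Big(\frac{G_{D\setminus\eta}(p,b)\,G_{D'}(a,b')}{G_{D'\setminus\eta}(p,b')\,G_D(a,b)}\Big)^h e^{\zeta\mu_D(\eta,D\setminus D')-\zeta\mu_{D'}(\eta,D'\setminus D)}.\tag{2.3}$$

To handle rough boundaries we normalize at unit scale. Let $\omega_a(z)$ be the probability that Brownian motion from $z$ reaches $\partial B(a,1)$ before leaving $D$. Define
$$K_D(a,b)=\lim_{z\to a,\,w\to b}\frac{G_D(z,w)}{\omega_a(z)\omega_b(w)}.$$
The limit exists by conformal mapping and reflection. If $b=\infty$ and $D$ is a slit plane near $\infty$, we use $|w|^{-1/2}$ for $\omega_b(w)$, and let $w\to\infty$ in the direction opposite to the slit.

By Koebe's theorem, $G_D(z,w)\le C$ when $|z-w|\ge\operatorname{dist}(z,\partial D)$. The strong Markov property, with $G_D\le G_{\mathbb S}$ in the second case, then gives
$$K_D(a,b)\le C\ \text{ if }|a-b|\ge3,\qquad K_D(a,\infty)\le C(1+|a|)^{1/2}\ \text{ if }D\subset\mathbb S.\tag{2.4}$$

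Suppose in (2.3) that $D$ and $D'$ agree in $B(a,1)$, that $D\cap B(p,1)\subset D'$, and that $\eta$ avoids $B(b',1)$. The factors $\omega$ at $a$ and $b'$ cancel, and those at $p$ and $b$ have ratio at most $1$. Hence
$$\frac{d\mathbb P_D}{d\mathbb P_{D'}}(\eta)\le\Big(\frac{K_{D\setminus\eta}(p,b)\,K_{D'}(a,b')}{K_{D'\setminus\eta}(p,b')\,K_D(a,b)}\Big)^h e^{\zeta\mu_D(\eta,D\setminus D')}.\tag{2.5}$$
The last factor is $1$ when $D\subset D'$.

### 2.4 Estimates

Call a prime end $a$ *exposed* if it is reached from an open unit disc contained in $D$ whose boundary passes through $a$. Write $a^*$ for the center of this disc. The next lemma is a continuum version of a familiar random walk estimate; compare [Ma].

**Lemma 2.2 [Exposed points].** *Let $a$ be exposed. Let $u\ge0$ be superharmonic in $D$ and harmonic in $B(a^*,1)$. Then $u(z)\ge c\,u(a^*)\omega_a(z)$ for $z\in(a,a^*)$ near $a$. In particular, if $a$ and $b$ are exposed and $|a-b|\ge5$, then $K_D(a,b)\ge cG_D(a^*,b^*)$.*

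*Proof.* Apply a Möbius map that sends the disc to the right half plane, $a$ to $0$ and $a^*$ to $1$. For an absolute constant $\delta>0$, the image of $B(a,1)$ contains $B(0,\delta)$. There $u(z)\ge cu(a^*)(\operatorname{Re}z)^+$ by Harnack's inequality.

Start a Brownian motion at $x\in(0,\delta)$, and let $X+iY$ be its exit point from $D\cap B(0,\delta)$. Optional stopping gives $\mathbb EX=x>0$ and $\mathbb E[X^2-Y^2]=x^2>0$. Therefore
$$\delta^2\omega_a(x)\le\mathbb E[X^2+Y^2]\le2\delta\,\mathbb E|X|\le4\delta\,\mathbb EX^+\le Cu(x)/u(a^*).$$
For the last claim, apply this to each variable of $G_D$. ∎

**Lemma 2.3 [Short connections].** *Let $a,b$ be exposed, with $|a-b|\ge5$. Suppose that $a^*$ and $b^*$ are joined by a path of length at most $30$ that stays at distance at least $1/2$ from $\partial D$. Then*
$$\mathbb P_D[\gamma\subset B(a,40),\ L(\gamma)\le C]\ge c.$$

*Proof.* Let $B=B(a,40)$, and let $D_1$ be the component of $D\cap B$ containing $a^*$. By (2.2), (2.4) and Lemma 2.2,
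$$\mathbb P_D[\gamma\subset D_1]\ge\big(K_{D_1}(a,b)/K_D(a,b)\big)^h\ge c.$$
By Markov's inequality it now suffices to prove $\mathbb E_DL(\gamma\cap B)\le C$.

Extend the given path by the two radii to $a$ and $b$. The hyperbolic metric of $D$ is comparable to $|dz|/\operatorname{dist}(z,\partial D)$. On each radius, $\operatorname{dist}(z,\partial D)$ equals the distance to the end point. So the extended path is a quasi-geodesic with absolute constants, and it lies within bounded hyperbolic distance of the geodesic from $a$ to $b$.

It follows that there is a conformal map $F$ from the strip $\{0<\operatorname{Im}w<\pi\}$ onto $D$, taking its two ends to $a$ and $b$, such that
$$|F'(k+i\pi/2)|\le Ce^{-c|k|},\qquad k\in\mathbb Z.$$
By (2.1), the density of expected length in the strip is bounded. Thus $\mathbb E_DL(\gamma\cap B)\le C\int_{F^{-1}(B)}|F'|^d\,dA$.

Consider the box $k\le\operatorname{Re}w\le k+1$. At distance at least $\delta$ from the boundary of the strip, Koebe's theorem gives $|F'|\le C\delta^{-3}e^{-c|k|}$. By Hölder's inequality, the rest of the box contributes at most $\operatorname{Area}(B)^{d/2}(2\delta)^{1-d/2}$. Take $\delta=e^{-c|k|/4}$ and sum over $k$. ∎

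Bounds of the following type appear in [HY].

**Lemma 2.4 [Crude estimate].** $\widehat{\mathbb E}\,e^{-L[0,\sigma_r]}\le Ce^{-cr}$.

*Proof.* Condition on $\gamma[0,\sigma_\rho]$, where $\rho\ge1$. Let $p$ be its tip and $D$ the remaining domain. Choose a unit vector $n$ such that the open ray from $p$ in direction $n$ lies in $D$ and $\operatorname{dist}(p+n,\partial D)\ge1/2$. Let $\xi$ be the arc of $D\cap\partial B(p,1)$ through $p+n$. It separates $p$ from $\infty$, and hence from $\mathbb S\cap\{|z|>\rho+1\}$.

Map $(\mathbb H;0,\infty)$ onto $(D;p,\infty)$ by $F$, normalized by $\operatorname{dist}(0,F^{-1}\xi)=1$. Brownian motion in $\mathbb H$ from $i/2$ hits each of $F^{-1}\xi$ and $F^{-1}(p,p+n]$ with probability at least $c$. Let $z=F(i/2)$ and $\delta=\operatorname{dist}(z,\partial D)$. By Beurling's estimate, $z$ is within $C\delta$ of both $\xi$ and $[p,p+n]$. So $|z-p-n|\le C\delta$, which forces $\delta\ge c$.

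Thus $|F'|\ge c$ on $B(i/2,1/4)$. With positive probability, $SLE$ in $\mathbb H$ acquires positive length in this disc before leaving the unit disc. Hence $\widehat{\mathbb E}[e^{-L[\sigma_\rho,\sigma_{\rho+1}]}\mid\mathcal F_{\sigma_\rho}]\le1-c$. Now iterate. ∎

## 3 Main Lemmas

In this section $R$ is large, $\Lambda=\log R$, and $\Gamma=\{|\arg z|<\pi/8\}$. We use three ambient configurations: $(\mathbb S;0,\infty)$, $(\mathbb H;0,R)$ and $(\Omega;0,R)$. Here
$$\Omega=\mathbb C\setminus\big(T\cup(T+R)\big),\qquad T=[-1,1]\cup\{-iy:y\ge0\},$$
and $0$ and $R$ are approached from above. So $\Omega$ agrees with $\mathbb H$ near the end points, but has no wall between them.

Stop the curve while it is in $B(0,R^3)$, and let $(D;a,b)$ be the remaining configuration. Then
$$K_D(a,b)\ge R^{-C}\tag{3.1}$$
at each of the following times:

- time $0$;
- in $\mathbb S$, any time $\tau_x$ with $x\ge0$, and any time $\sigma_r$ with $r\ge100$ and $a\notin-\Gamma$;
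- any time $\tau_x$ with $1\le x\le R-10$, provided that $\operatorname{Im}a\ge0$ in $\Omega$, or $\operatorname{Im}a\ge2$ in $\mathbb H$.

Indeed, $a$ is exposed in each case. If $b=R$, a Harnack chain of $O(\Lambda)$ discs joins $a^*$ to $R+i$, and Lemma 2.2 applies. If $b=\infty$, such a chain joins $a^*$ to a point $z$ with $|z|=R^4$ and $z\notin-\Gamma$. At that point $\lim_w|w|^{1/2}G_D(z,w)\ge c\operatorname{Re}\sqrt z-CR^{3/2}\ge1$ by the maximum principle, and Lemma 2.2 applies again.

### 3.1 Cutting out a piece

Here the ambient domain is $\mathbb S$ or $\Omega$. Let $J_t$ be the union of $\gamma[0,t]$ with $(-\infty,0]$ or with $T$, respectively. For $q\in\mathbb C$ and $|n|=1$, call a time $\sigma$ *open towards* $(q,n)$ if:

- $J_\sigma$ avoids the cone $q+n\Gamma$;
- $J_\sigma$ avoids an open disc of radius $10$, centered within distance $1$ of $q$, whose boundary contains $\gamma(\sigma)$;
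- $\gamma[0,\sigma]\subset\overline B(0,R^2)$, and in $\Omega$ also $\gamma[0,\sigma]\subset\overline{\mathbb H}$ and $|\gamma(\sigma)-R|\ge3$.

**Lemma 3.1.** *Let $\tau$ be $0$ or $\tau_x$, where $x\ge0$ in $\mathbb S$ and $1\le x\le R-10$ in $\Omega$. Put $a=\gamma(\tau)$. Let $\sigma\ge\tau$ be a stopping time that is open towards $(q,n)$ on an event $E\in\mathcal F_\sigma$, where $(q,n)$ is $\mathcal F_\tau$-measurable. Let $r\ge100$. Let $\varsigma$ be either $\sigma_r$ with $r\le|q-a|-5$, or $\tau_r$ with $r\le\operatorname{Re}\frac{q-a}n-5$. Then*
$$\mathbb E\big[e^{-L[\tau,\sigma]}\mathbf 1_E\mid\mathcal F_\tau\big]\le R^C\,\widehat{\mathbb E}\big[e^{-L[0,\varsigma]}\big].$$
*If $\operatorname{Re}\frac{q-z}n\ge9$ for all $z\in\gamma[\tau,\sigma]$ on $E$, the last expectation may be restricted to $\gamma[0,\varsigma]\subset\{\operatorname{Re}z>-50\}$.*

**Discussion.** We put a new target just ahead of the tip and let the curve finish there. We then run the curve backwards. The past has become an obstacle, and since $\mathbf c\le0$, removing it can only increase the loop factor. So nothing needs to be known about the shape of the past.

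*Proof.* Let $(D;a,b)$ be the configuration at time $\tau$. Put
$$S=q+n[0,\infty),\qquad D'=\mathbb C\setminus(J_\tau\cup S),\qquad \eta=\gamma[\tau,\sigma],\qquad p=\gamma(\sigma).$$
On $E$ we have $\operatorname{dist}(J_\sigma,S)\ge3$. A loop of diameter $s$ that meets $\eta$ and $S$ must meet $B(q,Cs)$. So $\mu_D(\eta,S)\le C\Lambda$ by Lemma 2.1(1,2).

The configuration $(D'\setminus\eta;p,q)$ satisfies the assumptions of Lemma 2.3. In particular its kernel $K$ is at least $c$. By (2.4), (2.5) and (3.1), on $E$,
$$\frac{d\mathbb P_D}{d\mathbb P_{D'}}(\eta)\le R^CK_{D'}(a,q)^h.\tag{3.2}$$
By Lemma 2.3, at the cost of a constant factor we may require that under $\mathbb P_{D'}$ the rest of the curve stays in $B(p,40)$ and has length at most $C$.

Reverse the whole curve. Apply the map $z\mapsto(q-z)/n$, which takes $\mathbb C\setminus S$ to $\mathbb S$, and stop at $\varsigma$. The resulting path has length at most $L(\eta)+C$. Its tip is at distance at least $5$ from the image of $a$, and lies outside $-\Gamma$. Under the additional assumption, the path lies in $\{\operatorname{Re}z>-50\}$.

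Finally apply (2.5) to $(D';q,a)$ and $(\mathbb C\setminus S;q,\infty)$. There is no loop factor, because $D'\subset\mathbb C\setminus S$. By (2.4) and (3.1), the law of the reversed path has density at most $R^CK_{D'}(a,q)^{-h}$ with respect to $\widehat{\mathbb P}$ on the paths just described. This kernel cancels the one in (3.2). ∎

Together with Lemma 2.4, this gives
$$\mathbb E\big[e^{-L[\tau,\sigma]}\mathbf 1_E\mid\mathcal F_\tau\big]\le R^Ce^{-c|q-a|}.\tag{3.3}$$
The bound is trivial when $|q-a|<105$.

We will often take $\sigma$ to be the first time that $\gamma$ comes within distance $10$ of a closed set $Q$, each point $q$ of which is the vertex of a cone $q+n\Gamma\subset Q$. Provided that $J_0$ avoids the relevant disc and cone, the first two conditions for openness then hold with $q$ in a fixed $1$-net of $Q$. Summing (3.3) over $q$ costs only a factor $R^C$.

### 3.2 Gluing in a piece

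Here the ambient domain is $\mathbb S$ or $\mathbb H$. Let $(D;a,b)$ be the configuration at time $\tau_x$, where $x\ge0$, and assume $\gamma[0,\tau_x]\subset B(0,R^2)$.

Let $S$ be a ray from $q\in D$ pointing to the right, with $\operatorname{Re}q\ge x'+5$ for some $x'>x$. Give $D'=D\setminus S$ the target $q$. For $\eta=\gamma[\tau_x,\tau_{x'}]$, inequality (2.5) with the two domains exchanged gives
$$\frac{d\mathbb P_D}{d\mathbb P_{D'}}(\eta)\ge R^{-C}K_{D'}(a,q)^h,\tag{3.4}$$
whenever (3.1) applies at time $\tau_{x'}$.

Call a reference path $\gamma[0,\tau_r]$ *tapered* if each of its points $z$ satisfies
$$|\operatorname{Im}(z-\gamma(\tau_r))|\le(1+r-\operatorname{Re}z)\Lambda^2.\tag{3.5}$$
Put $\beta=\pi\zeta/12=\Theta/(2\pi)$.

**Lemma 3.2.** *Let $100\le r\le R$, and let $e$ be a point with $\operatorname{Re}e=r$. Let $\mathcal G$ be a set of tapered paths $\gamma[0,\tau_r]$ in $B(0,R^2)$ that have length at most $u$ and end within $1/2$ of $e$. Let $V$ be their union. For a unit vector $n$ with $|\arg n|\le\Lambda^{-2}/4$, define*
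$$\Psi(z)=a+10+n(e-z),$$
*and let $x<x'\le\operatorname{Re}\Psi(0)-5$. In $\mathbb H$, assume also that $x'\le R-10$, that $\operatorname{Im}a\ge50$, and that $\Psi(V)$ lies above height $y\ge2$ in a vertical strip of width $\ell$. Then*
$$\mathbb P\big[L[\tau_x,\tau_{x'}]\le u+C,\ \gamma[\tau_x,\tau_{x'}]\subset B(a,40)\cup\Psi(V)\mid\mathcal F_{\tau_x}\big]\ge\widehat{\mathbb P}[\mathcal G]\exp\Big(-C\Lambda^3-\frac{\beta\ell}y\Big).$$
*The term $\beta\ell/y$ is absent in $\mathbb S$.*

*Proof.* Put $q=\Psi(0)$, $S=\Psi((-\infty,0])$ and $D'=D\setminus S$. If $z\in V$ and $s=r-\operatorname{Re}z$, then (3.5) gives
$$\operatorname{Re}\Psi(z)\ge x+9+s/2.\tag{3.6}$$
So the part of $\Psi(V)$ within distance $s$ of $\{\operatorname{Re}z\le x\}$ is covered by $C\Lambda^2$ discs of radius $s$, and it is empty for $s<9$. Sum over dyadic $s$ and use Lemma 2.1(1,2,4). For each $\eta\in\Psi(\mathcal G)$ we get
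$$\zeta\mu_{\mathbb C\setminus S}(\eta,\mathbb C\setminus D)\le C\Lambda^3+\beta\ell/y.$$

The tip $p$ of $\eta$ is within $1/2$ of $a+10$, and is exposed by the disc centered at $p-n$. So $(D'\setminus\eta;a,p)$ satisfies the assumptions of Lemma 2.3. By (2.5), $SLE$ in $(D';q,a)$ begins with a path of $\Psi(\mathcal G)$ with probability at least
$$K_{D'}(a,q)^{-h}\,\widehat{\mathbb P}[\mathcal G]\exp(-C\Lambda^3-\beta\ell/y).$$
With conditional probability at least $c$, it then finishes inside $B(a,40)$ with additional length at most $C$. Reverse this curve, stop it at $\tau_{x'}$, and apply (3.4). The kernels cancel again. ∎

### 3.3 The line tension

Define the decreasing functions
$$A(r)=\widehat{\mathbb E}\big[e^{-L[0,\tau_r]};\ \gamma[0,\tau_r]\subset\{\operatorname{Re}z>-50\}\big]$$
and $\bar A(r)$, which is given by the same formula with $\sigma_r$ in place of $\tau_r$.

**Lemma 3.3.** *Let $200\le r\le R$.*

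1. *$A(r)\ge R^{-C(1+s)}A(r-s)$ for $0\le s\le r$.*
2. *At least half of $A(r)$ comes from paths in $B(0,R^2)$ that satisfy (3.5) with $\Lambda^2/2$ in place of $\Lambda^2$.*
3. *$\bar A(r)\le R^CA(r)$.*

*Proof.* 1. At time $\tau_x$, put a horizontal slit at $q=a+10$. Lemma 2.3, (3.4) and Lemma 2.4 give $A(x+1)\ge R^{-C}(A(x)-Ce^{-cR^2})$. Since $A(0)=1$, induction shows that the subtracted term is negligible for $x\le R$. The claim follows by iteration.

2\. By part 1 and Lemma 2.4, paths leaving $B(0,r\Lambda^2/100)$ contribute $o(A(r))$. For an integer $s\in[10,r]$, put $x=r-s$, $a=\gamma(\tau_x)$ and
$$Q=\{\operatorname{Re}z\ge x+10,\ |\operatorname{Im}(z-a)|\ge s\Lambda^2/100\}.$$
Apply (3.3) with $n=e^{\pm i\pi/4}$. The remaining paths that reach $Q$ contribute at most
$$A(x)R^Ce^{-cs\Lambda^2}\le A(r)R^{Cs}e^{-cs\Lambda^2}.$$
The sum over $s$ is $o(A(r))$.

Let $z$ be a point on any other path, and take $s=\lceil r-\operatorname{Re}z\rceil+10$. If $s\le r$, neither $z$ nor the tip lies in $Q$, so their heights differ by at most $s\Lambda^2/50$. If $s>r$, the same bound follows from the bound on the diameter.

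3\. Use Lemma 3.1 with $\tau=0$, $\sigma=\sigma_r$, $q=(r+10)n$ and $\varsigma=\tau_r$. Sum over $O(r)$ directions $n$ approximating $\gamma(\sigma_r)/r$. ∎

**Theorem 3.4.** *There is $m\in(0,\infty)$ such that each of $\log A(r)$, $\log\bar A(r)$ and $\log\widehat{\mathbb E}\,e^{-L[0,\tau_r]}$ equals $-mr+O(\log^3r)$ as $r\to\infty$.*

*Proof.* Let $r,r'\ge200$ and $R=r+r'$. Apply Lemma 3.1 between $\tau_r$ and $\tau_R$, with $n=1$ and $\varsigma=\sigma_{r'}$. Sum over the unit interval containing $\gamma(\tau_R)$. With Lemmas 2.4 and 3.3, this gives $A(R)\le R^CA(r)A(r')$.

For the reverse inequality, sort the paths of Lemma 3.3(2) for $A(r')$ by their end point and their length, each to within $1$. Lengths above $R^2$ are negligible. We obtain $\mathcal G$, $e$ and $u$ as in Lemma 3.2, with $\widehat{\mathbb P}[\mathcal G]\ge R^{-C}\exp(u)A(r')$. That lemma with $n=1$, together with (3.6), gives $A(R)\ge e^{-C\Lambda^3}A(r)A(r')$.

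Thus $g=-\log A$ satisfies
$$|g(r+r')-g(r)-g(r')|\le C\log^3(r+r').$$
So $\lim_k2^{-k}g(2^kr)$ exists and differs from $g(r)$ by $O(\log^3r)$. The limit is additive and increasing in $r$, so it equals $mr$ for some finite $m$.

Since $\sigma_r\le\tau_r$, we have $A\le\bar A$. Lemma 2.4 now gives $m>0$, and Lemma 3.3(3) gives the claim for $\bar A$. Finally, Lemma 3.1 between times $0$ and $\tau_R$ gives
$$A(R)\le\widehat{\mathbb E}\,e^{-L[0,\tau_R]}\le R^C\bar A(R)+Ce^{-cR^2}.\qquad∎$$

We record a consequence, valid in $\mathbb S$ for $0\le x<x'\le R$, and in $\Omega$ for $1\le x<x'\le R-10$. Let $I$ be a unit interval on $\{\operatorname{Re}z=x'\}$. By Lemma 3.1 and Theorem 3.4,
$$\mathbb E\big[e^{-L[\tau_x,\tau_{x'}]};\ \gamma(\tau_{x'})\in I\mid\mathcal F_{\tau_x}\big]\le\exp\big(-m\operatorname{dist}(\gamma(\tau_x),I)+C\Lambda^3\big).\tag{3.7}$$
Here the curve is restricted to $B(0,R^2)$, and in $\Omega$ also to $\overline{\mathbb H}$. Summing over $I$ gives the bound $\exp(-m(x'-x)+C\Lambda^3)$.

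The last lemma supplies nearly straight pieces with adjustable length. Put $v=m/d$.

**Lemma 3.5.** *Let $\Lambda^{20}\le r\le R/2$, $w=\sqrt r\Lambda^2$ and $|u_0-vr|\le\sqrt r\Lambda^3$. There are $\mathcal G$, $e$ and $u$ as in Lemma 3.2 such that*
$$V\subset[-100,r]\times[-2w,2w],\qquad|u-u_0|\le3w,\qquad\widehat{\mathbb P}[\mathcal G]\ge\exp(u-mr-C\Lambda^6).$$

*Proof.* Start from the paths of Lemma 3.3(2). We discard three classes, each of which contributes at most $\exp(-mr-c\Lambda^4)=o(A(r))$.

The first class has $|\operatorname{Im}\gamma(\tau_x)|>w/2$ for some integer $x\le r$. Apply (3.7) from $0$ to $x$ and from $x$ to $r$. The total distance is at least $r+cw^2/r=r+c\Lambda^4$.

The second class consists of the other paths that reach $Q=\{|\operatorname{Im}z|\ge w\}$. Suppose that the first approach to within $10$ of $Q$ occurs between $\tau_x$ and $\tau_{x+1}$. Apply (3.7) before $\tau_x$ and after $\tau_{x+1}$, and (3.3) in between. This gives the bound $\exp(-mr-cw+C\Lambda^3)$.

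The third class has $|L[0,\tau_r]-vr|>w$. By Theorem 3.4 and scaling,
$$\widehat{\mathbb E}\,e^{-sL[0,\tau_r]}\le\exp(-ms^{1/d}r+C\Lambda^3),\qquad 1/2\le s\le2.$$
Use Chebyshev's inequality with $s=1\pm\delta w/r$, where $\delta$ is a small constant.

Now choose $\vartheta$ with $\vartheta^{d-1}vr=u_0$. Then $\vartheta=1+O(\Lambda^3/\sqrt r)$. Carry out the above with $r'=r/\vartheta$ in place of $r$, and dilate the remaining paths by $\vartheta$. The dilation preserves $\widehat{\mathbb P}$, and the dilated paths are tapered and lie in the stated rectangle. A length $L'$ becomes $L=\vartheta^dL'$, where $|L-u_0|\le2w$. Since $dv=m$,
$$L-L'=(\vartheta^d-1)(vr'+O(w))=m(r-r')+O(\Lambda^6).$$
So the dilated paths contribute at least $\exp(-mr-C\Lambda^6)$ to $\widehat{\mathbb E}\,e^{-L[0,\tau_r]}$. Sort them by end point and length as before. ∎

## 4 Proofs of the Main Theorems

By scaling, we may work in $(\mathbb H;0,R)$ with $M=mR$. The weight $e^{-\lambda L}$ becomes $e^{-L}$, and the event $\{L\le\varepsilon\}$ becomes $\{L\le vR\}$.

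For nonnegative $\varphi\in H^1_0[0,1]$, put
$$\mathcal I(\varphi)=\int_0^1\Big(\frac m2\varphi'^2+\frac\beta\varphi\Big)ds,$$
omitting the second term when $\beta=0$. For $b>0$, define $\varphi_b$ by
$$\varphi_b\Big(\frac{t-\sin t}{2\pi}\Big)=b\,\frac{1-\cos t}{2\pi},\qquad0\le t\le2\pi.$$
Direct computation gives $\varphi_b''=-b^3/(2\pi\varphi_b^2)$ and $\mathcal I(\varphi_b)=mb^2/2+\Theta/b$.

Suppose $\beta>0$, and let $\varphi_*=\varphi_b$ with $b=(\Theta/m)^{1/3}$. Then $m\varphi_*''=-\beta/\varphi_*^2$. Convexity of $1/\varphi$ and integration by parts give
$$\mathcal I(\varphi)\ge\mathcal I(\varphi_*)+\frac m2\int_0^1(\varphi'-\varphi_*')^2ds.$$
The boundary terms vanish because, at distance $s$ from an end point, $\varphi_*'=O(s^{-1/3})$ and $\varphi-\varphi_*=O(s^{1/2})$. So $\varphi_*$ is the unique minimizer. For every $\kappa\le8/3$ we thus have
$$\mathcal I_*:=\inf\mathcal I=\inf_b\mathcal I(\varphi_b)=\tfrac32\,\Theta^{2/3}m^{1/3}.\tag{4.1}$$

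**Lemma 4.1 [Upper bound].** *We have $\mathbb E_{\mathbb H}e^{-L}\le\exp(-mR-(\mathcal I_*-o(1))R^{1/3})$.*

*Suppose $\kappa<8/3$ and $\delta>0$. Let $E_\delta$ be the event that the image of $\gamma$ under $x+iy\mapsto(x/R,y/R^{2/3})$ is at Hausdorff distance more than $\delta$ from the graph of $\varphi_*$. Then there is $\delta'>0$ such that, for large $R$,*
$$\mathbb E_{\mathbb H}[e^{-L};E_\delta]\le\exp(-mR-(\mathcal I_*+\delta')R^{1/3}).$$

*Proof.* By (2.2), (2.4) and (3.1), for any event $E$,
$$\mathbb E_{\mathbb H}[e^{-L};E]\le R^C\,\mathbb E_\Omega\big[e^{-L-\zeta\mu_\Omega(\gamma,\Omega\setminus\mathbb H)};\ E,\ \gamma\subset\overline{\mathbb H}\big].\tag{4.2}$$
Call $E$ *negligible* if $\mathbb E_\Omega[e^{-L};E,\gamma\subset\overline{\mathbb H}]\le\exp(-mR-R^{0.35})$. Leaving $B(0,R^2)$ is negligible, by (3.3) with radial cones. From now on the curve lies in $\overline{\mathbb H}\cap B(0,R^2)$.

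Put $\ell=R^{3/4}$, $w=R^{3/5}$ and $N=\lfloor R\rfloor-10$. Choose integers $1=x_0<\dots<x_k=N$ with gaps $(1+o(1))\ell$. Let $y_j=\lfloor\operatorname{Im}\gamma(\tau_{x_j})\rfloor$. There are at most $R^{Ck}=\exp(o(R^{1/3}))$ possible sequences $(y_j)$.

**Step 1: the ends are low.** The event $y_0>w/4$ is negligible. Indeed, (3.3) between times $0$ and $\tau_1$ gives a factor $e^{-cw}$, and (3.7) from $\tau_1$ to $\tau_N$ gives $e^{-mR+C\Lambda^3}$.

The event $y_k>w/4$ is negligible in the same way. Here we apply (3.3) after $\tau_N$, with $Q=\{\operatorname{Re}z\ge R,\ \operatorname{Im}z\le0\}$ and $n=e^{-i\pi/4}$. The curve must approach $Q$ because it ends at $R$.

**Step 2: heights change slowly.** Suppose $|\operatorname{Im}\gamma(\tau_x)-y_j|>w/4$ for some integer $x\in[x_j,x_{j+1}]$. Apply (3.7) across $[1,x_j]$, $[x_j,x]$ and $[x,N]$. The total distance exceeds $R$ by at least $cw^2/\ell=cR^{0.45}$. So this event is negligible.

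**Step 3: the whole curve stays in a tube.** Fix a sequence $(y_j)$ that has not been excluded. Let $f$ be its linear interpolation, extended by constants. Its slopes are $o(1)$. Put
$$Q=\{\operatorname{Re}z\le-w\}\cup\{\operatorname{Re}z\ge R+w\}\cup\{|\operatorname{Im}z-f(\operatorname{Re}z)|\ge w\},$$
and let $\sigma$ be the first time that $\gamma$ is within $10$ of $Q$.

We use the directions $e^{3\pi i/4}$, $1$, $e^{i\pi/4}$ and $e^{-i\pi/4}$ on the left, right, upper and lower parts of $Q$. Only points $q$ with $\operatorname{Im}q\ge-11$ occur. In the lower part this forces $\operatorname{Re}q\ge x_1$. So the discs and cones avoid $T$, and $\sigma$ is open.

Let $\tau$ be the last of the times $0,\tau_1,\dots,\tau_N$ before $\sigma$. Outside the events of Steps 1 and 2, $\operatorname{dist}(\gamma(\tau),Q)\ge w/3$. For each possible choice of $\tau$, apply (3.7) up to $\tau$, then (3.3), and then (3.7) from the next time in the list, if there is one. This gives the bound $\exp(-mR-cw+C\Lambda^3)$. Even after summing over $(y_j)$, reaching $Q$ is negligible.

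**Step 4: the repulsion.** By (3.7), the contribution of a fixed sequence $(y_j)$ to $\mathbb E_\Omega e^{-L}$ is at most
$$\exp\Big(-mR-(1-o(1))\sum_j\frac{m(y_{j+1}-y_j)^2}{2\ell}+Ck\Lambda^3\Big).$$
If $\max y_j>R^{0.7}$, the sum is at least $cR^{0.4}$ by the Cauchy–Schwarz inequality, so these sequences are negligible.

For the remaining curves, $\gamma$ crosses each rectangle $[x_j,x_{j+1}]\times[0,y_j+2w]$ from left to right. A loop in the strip $\{x_j<\operatorname{Re}z<x_{j+1}\}$ that meets the top and bottom of this rectangle lies in $\Omega$, and meets both $\gamma$ and $\Omega\setminus\mathbb H$. Different strips give disjoint families of loops, and $y_j+2w=o(\ell)$.

By Lemma 2.1(3), the contribution of $(y_j)$ to (4.2) is therefore at most $\exp(-mR-(1-o(1))\Sigma+o(R^{1/3}))$, uniformly in $(y_j)$, where
$$\Sigma=\sum_{j<k}\Big(\frac{m(y_{j+1}-y_j)^2}{2\ell}+\frac{\beta\ell}{y_j+2w}\Big).$$

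**Step 5: passing to the limit.** Let $R\to\infty$ along a sequence, with choices of $(y_j)$ for which $\Sigma/R^{1/3}$ is bounded. The functions $s\mapsto R^{-2/3}f(Rs)$ are bounded in $H^1[0,1]$, and their end values tend to $0$. A subsequence converges weakly and uniformly to some $\varphi\ge0$ in $H^1_0$. Along it, lower semicontinuity and Fatou's lemma give $\liminf\Sigma/R^{1/3}\ge\mathcal I(\varphi)$.

Hence $\Sigma\ge(\mathcal I_*-o(1))R^{1/3}$ uniformly, which proves the first claim. If the chosen sequences come from curves in $E_\delta$, then $\varphi\ne\varphi_*$, by Step 3 and because $w=o(R^{2/3})$. Uniqueness of the minimizer gives the second claim. ∎

**Lemma 4.2 [Lower bound].** $\mathbb P_{\mathbb H}[L\le vR]\ge\exp(vR-mR-(\mathcal I_*+o(1))R^{1/3})$.

**Discussion.** We glue about $R^{1/4}$ pieces along a cycloid. The length of each piece is chosen to correct the error left by its predecessors. The pieces become short near the ends, so the final error is small.

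*Proof.* Fix $b>0$; constants in this proof may depend on $b$. Put $Y(x)=R^{2/3}\varphi_b(x/R)$ and $\rho(x)=x\wedge(R-x)$. Then $Y\asymp\rho^{2/3}$ and $|Y'|\le C\rho^{-1/3}$.

Let $t=\Lambda^{100}$. Choose $t=x_0<\dots<x_k=R-t$ with
$$\ell_j:=x_{j+1}-x_j\asymp\rho(x_j)^{3/4}.$$
Then $k=O(R^{1/4})$. Put $w_j=\sqrt{\ell_j}\,\Lambda^2$, $a_j=\gamma(\tau_{x_j})$ and $v'=v-R^{-0.7}$.

By scaling, and since $SLE$ follows a given tube with positive probability, the event
$$\gamma[0,\tau_t]\subset B(0,3t),\qquad\operatorname{Im}a_0\in[t,2t],\qquad L[0,\tau_t]\le Ct^d$$
has probability at least $c$. On it, define
$$z_j=x_j+i\big(\operatorname{Im}a_0+Y(x_j)-Y(t)\big).$$
Note that $\operatorname{Im}z_j\ge Y(x_j)$.

We construct successive events $E_j$ and numbers $u_j$ so that, on $E_0\cap\dots\cap E_j$,
$$|a_{j+1}-z_{j+1}|\le Cw_j,\qquad\Big|\sum_{i\le j}u_i-v'(x_{j+1}-x_0)\Big|\le Cw_j,\qquad L[\tau_{x_j},\tau_{x_{j+1}}]\le u_j+C.\tag{4.3}$$

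Given the earlier steps, put
$$r_j=|z_{j+1}-a_j|,\qquad\tilde u_j=v'(x_{j+1}-x_0)-\sum_{i<j}u_i.$$
The segment $[a_j,z_{j+1}]$ has slope $O(\Lambda^{-30})$. Also $r_j-\ell_j=O(w_j)$ and $\tilde u_j-vr_j=O(w_j)$. So Lemma 3.5 applies with $r=r_j$ and with $\tilde u_j$ as the prescribed length. It gives $\mathcal G$, $e$ and $u_j$.

Choose $n$ so that $ne$ has the direction of $z_{j+1}-a_j$. Then $|\arg n|\le\Lambda^{-2}/4$. Since $|e|\ge r_j$, we have $\operatorname{Re}\Psi(0)\ge x_{j+1}+10$. The set $\Psi(V)$ lies within $Cw_j$ of $[a_j,z_{j+1}]$. In particular it lies above height $(1-o(1))Y(x_j)$, in a strip of width $(1+o(1))\ell_j$.

Let $E_j$ be the event of Lemma 3.2. It implies (4.3), with constants that do not depend on those of the earlier steps. Its conditional probability is at least
$$p_j=\exp\Big(u_j-mr_j-(1+o(1))\frac{\beta\ell_j}{Y(x_j)}-C\Lambda^6\Big).$$

The numbers $p_j$ are $\mathcal F_{\tau_{x_j}}$-measurable, so $\mathbb E[\prod_j\mathbf 1_{E_j}/p_j\mid\mathcal F_{\tau_t}]\ge1$. Thus the conditional probability of $\bigcap E_j$ is at least the infimum of $\prod p_j$ on that event. There,
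$$r_j\le\ell_j+\frac12\int_{x_j}^{x_{j+1}}Y'^2dx+C\rho(x_j)^{-1/3}w_j+C\Lambda^4.$$
The last two terms sum to $O(R^{7/24}\Lambda^4)=o(R^{1/3})$. Moreover,
$$\sum_j\frac{\ell_j}{Y(x_j)}\le(1+o(1))\int_0^R\frac{dx}Y,\qquad\sum_ju_j=vR-R^{0.3}+O(t).$$
Therefore
$$\prod_jp_j\ge\exp\big(vR-mR-(\mathcal I(\varphi_b)+o(1))R^{1/3}\big).$$

The last tip $a_k$ has abscissa $R-t$ and height $\operatorname{Im}a_0+o(t)$. By Lemma 2.3, scaled by $t/10$, the curve finishes with additional length at most $Ct^d$ with probability at least $c$. Its total length is then at most
$$vR-R^{0.3}+Ck+Ct^d\le vR.$$
Taking the infimum over $b$ in (4.1) completes the proof. ∎

*Proof of Theorem 1.1.* We have $\mathbb P_{\mathbb H}[L\le vR]\le e^{vR}\,\mathbb E_{\mathbb H}e^{-L}$. So Lemmas 4.1 and 4.2 give matching bounds for both quantities. Now use $mR=M$, $\mathcal I_*R^{1/3}=\frac32\Theta^{2/3}M^{1/3}$ and $mR-vR=\kappa M/(8+\kappa)$. ∎

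*Proof of Theorem 1.2.* We also have $\mathbb P_{\mathbb H}[E_\delta,\,L\le vR]\le e^{vR}\,\mathbb E_{\mathbb H}[e^{-L};E_\delta]$. By Lemma 4.1 and Theorem 1.1, the probability of $E_\delta$ under either the weighted or the conditioned law is at most $\exp(-\delta'R^{1/3}/2)$ for large $R$. After scaling the end points back to $0$ and $1$, the limiting profile is
$$R^{-1/3}\varphi_*=(\Theta/M)^{1/3}\varphi_1,$$
and the graph of $\varphi_1$ is the cycloid in the statement. ∎

## References

[Af] I. Affleck, Universal term in the free energy at a critical point and the conformal anomaly, *Phys. Rev. Lett.* 56 (1986).

[BM] M. T. Barlow and R. Masson, Exponential tail bounds for loop-erased random walk in two dimensions, *Ann. Probab.* 38 (2010).

[Be] V. Beffara, The dimension of the SLE curves, *Ann. Probab.* 36 (2008).

[BCN] H. W. J. Blöte, J. L. Cardy and M. P. Nightingale, Conformal invariance, the central charge, and universal finite-size amplitudes at criticality, *Phys. Rev. Lett.* 56 (1986).

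[Du] J. Dubédat, Duality of Schramm–Loewner evolutions, *Ann. Sci. Éc. Norm. Supér.* 42 (2009).

[HW] J. M. Hammersley and D. J. A. Welsh, Further results on the rate of convergence to the connective constant of the hypercubical lattice, *Quart. J. Math.* 13 (1962).

[HY] N. Holden and Y. Yuan, Regularity of the Schramm–Loewner evolution: up-to-constant variation and modulus of continuity, *Ann. Probab.* 52 (2024).

[Io] D. Ioffe, Ornstein–Zernike behaviour and analyticity of shapes for self-avoiding walks on $\mathbb Z^d$, *Markov Process. Related Fields* 4 (1998).

[La] G. F. Lawler, Partition functions, loop measure, and versions of SLE, *J. Stat. Phys.* 134 (2009).

[LR] G. F. Lawler and M. A. Rezaei, Minkowski content and natural parameterization for the Schramm–Loewner evolution, *Ann. Probab.* 43 (2015).

[LSW] G. F. Lawler, O. Schramm and W. Werner, Conformal restriction: the chordal case, *J. Amer. Math. Soc.* 16 (2003).

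[LS] G. F. Lawler and S. Sheffield, A natural parametrization for the Schramm–Loewner evolution, *Ann. Probab.* 39 (2011).

[LV] G. F. Lawler and F. Viklund, Convergence of loop-erased random walk in the natural parameterization, *Duke Math. J.* 170 (2021).

[LW] G. F. Lawler and W. Werner, The Brownian loop soup, *Probab. Theory Related Fields* 128 (2004).

[Ma] R. Masson, The growth exponent for planar loop-erased random walk, *Electron. J. Probab.* 14 (2009).

[RZ] M. A. Rezaei and D. Zhan, Higher moments of the natural parameterization for SLE curves, *Ann. Inst. Henri Poincaré Probab. Stat.* 53 (2017).

[RS] S. Rohde and O. Schramm, Basic properties of SLE, *Ann. of Math.* 161 (2005).

[Sch] O. Schramm, Scaling limits of loop-erased random walks and uniform spanning trees, *Israel J. Math.* 118 (2000).

[Z1] D. Zhan, Reversibility of chordal SLE, *Ann. Probab.* 36 (2008).

[Z2] D. Zhan, Exponential integrability of SLE Minkowski content, arXiv:2611.34878 (2026).
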